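\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,url}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{exes}[equation]{Examples}
\newtheorem*{rem}{Remark}
\newcommand{\Qb}{\overline{\mathbf Q}}
\newcommand{\kk}{\mathbf k}
\newcommand{\OO}{\mathcal O}
\newcommand{\ff}{\boldsymbol f}
\DeclareMathOperator{\ord}{ord}

\title{Sections of power series and global relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the descent theorem of Mahler's method to power series that need not
satisfy any functional equation. We assume that the coefficients grow polynomially
and that, for infinitely many $m$, the sections modulo $m$ span a space of
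dimension $o((\log m/\log\log m)^2)$. A linear relation between the values of such
series at an arbitrary algebraic point, if it holds at one place, then holds at
every place where the point lies in the open unit disc. We deduce results of
linear independence and transcendence.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A power series with algebraic coefficients can vanish at an algebraic point for no
visible reason. Transcendence methods normally exclude such accidents by means of
an equation satisfied by the series. For $E$-functions this is a differential
equation. F.~Beukers \cite{Be} showed that, away from its singularities, every
relation between values lifts to a relation between functions.

In Mahler's theory the corresponding lifting theorem is due to P.~Philippon
\cite{Ph}, who derived it from Ku.~Nishioka's theorem \cite{Ni} by Galois theory.
B.~Adamczewski and C.~Faverjon refined it in \cite{AF1}, and have since treated
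several points and several equations at once, see \cite{AF2}. The main consequence
drawn in \cite{Ph} is the following descent theorem. The inclusion of the singular
points is credited there to Adamczewski and Faverjon.

\begin{thm}[{\cite[Th\'eor\`eme 1.5]{Ph}}]\label{thm:Ph}
Let $\kk\subset\mathbf C$ be a number field and $q\ge2$ an integer. Let $\ff(z)$
be a vector of series of $\kk[[z]]$ satisfying $\ff(z)=A(z)\ff(z^q)$, where $A(z)$
has entries in $\kk[z]$ and nonzero determinant. Let $\alpha\in\kk$,
$0<|\alpha|<1$. Components of $\ff(\alpha)$ that are linearly independent over
$\kk$ are linearly independent over $\Qb$.
\end{thm}

Much less is known without a fixed equation. Certain infinite chains of equations
have been studied since the work of J.H.~Loxton and A.J.~van der Poorten
\cite{LP}. The Subspace Theorem applies to coefficient sequences of linear
complexity when $1/\alpha$ is an integer \cite{AB1}. Its quantitative forms allow
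an extra factor $(\log n)^\eta$ in the complexity, for $\eta<1/11$ in \cite{BE}
and $\eta<1/2$ in \cite{St}. At a general algebraic point, however, it requires
repetitions that are long in terms of the height of $\alpha$ \cite{AB2}, or long
repetitions with few mismatches \cite{LOW,Ng}.

\medskip

We show here that in Theorem~\ref{thm:Ph} the equation can be replaced by a bound
on the dimension of one vector space, and that this dimension may tend to
infinity. No restriction is placed on the algebraic point.

Let $\kk$ be a number field. We call $f=\sum a_nz^n\in\kk[[z]]$ \emph{tempered}
if there is $c>0$ with the following property. For every $n$, some positive
integer $q_n\le(n+2)^c$ makes $q_na_0,\dots,q_na_n$ algebraic integers whose
conjugates all have modulus at most $(n+2)^c$. If $\alpha\in\kk$ and $v$ is a
place with $|\alpha|_v<1$, such a series has a value $f(\alpha)_v$ in the
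completion $\kk_v$.

The \emph{sections of $f$ modulo $m$} are the series $\sum_na_{mn+j}x^n$,
$0\le j<m$. For a finite family $\ff$ we write $r_{\ff}(m)$ for the dimension of
the $\kk$-vector space spanned by the sections modulo $m$ of its members. Our
hypothesis is
\begin{equation}\label{eq:hyp}
\liminf_{m\to\infty}\ r_{\ff}(m)\Big(\frac{\log\log m}{\log m}\Big)^2=0 .
\end{equation}
The series of Theorem~\ref{thm:Ph} are tempered, and for them $r_{\ff}(q^i)$ is
bounded. The examples in~\ref{exes} give many others.

\begin{thm}\label{thm:main}
Let $f\in\kk[[z]]$ be a tempered series satisfying~\eqref{eq:hyp}, and let
$\alpha\in\kk^\times$. Suppose that $f(\alpha)_v=0$ at one place $v$ with
$|\alpha|_v<1$. Then $f(\alpha)_w=0$ at every place $w$ with $|\alpha|_w<1$, and
$f=(z-\alpha)g$ for a tempered series $g$.
\end{thm}

In the language used by E.~Bombieri for $G$-functions \cite{Bo}, every linear
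relation between such values is \emph{global}. Galois conjugation then gives the
extension of Theorem~\ref{thm:Ph}.

\begin{thm}\label{thm:desc}
Let $\kk\subset\mathbf C$, let $\ff=(f_1,\dots,f_\ell)$ be a family of tempered
series of $\kk[[z]]$ satisfying~\eqref{eq:hyp}, and let $\alpha\in\kk$,
$0<|\alpha|<1$. If $f_1(\alpha),\dots,f_\ell(\alpha)$ are linearly independent
over $\kk$, they are linearly independent over $\Qb$. In any case, each
$f_i(\alpha)$ belongs to $\kk$ or is transcendental.
\end{thm}

The same holds at the finite places. Under a stronger hypothesis we reach
relations of every degree.

\begin{thm}\label{thm:alg}
Let $\ff=(f_1,\dots,f_\ell)$ be a family of tempered series of $\kk[[z]]$ with
$\liminf r_{\ff}(m)\log\log m/\log m=0$, and let $\alpha\in\kk^\times$. The ideal
of algebraic relations over $\Qb$ between $f_1(\alpha)_v,\dots,f_\ell(\alpha)_v$
is the same for all places $v$ of $\Qb$ with $|\alpha|_v<1$. It is generated by
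polynomials with coefficients in $\kk$.
\end{thm}

The algebraic alternative in Theorem~\ref{thm:desc} can often be excluded.

\begin{cor}\label{cor:tr}
Let $f$ satisfy~\eqref{eq:hyp}, with coefficients in $\{0,1\}$ that are not
eventually periodic. Let $\alpha$ be algebraic with $0<|\alpha|<1$. If $\alpha$
is not a unit and has no conjugate of modulus $1$, then $f(\alpha)$ is
transcendental.
\end{cor}

For instance, the sum of $(2/3)^n$ over the integers $n$ that have a prime number
of binary digits $1$ is transcendental.

We should say what is not achieved. One would like to allow
$r_{\ff}(m)\le m^{\varepsilon}$, and our argument falls short of this. The reason
is given at the end of Section~\ref{sec:place}. Sparse series such as
$\sum z^{n^3}$ are out of reach, and Mahler functions that are not tempered are
not covered. Finally, we do not claim that $g$ belongs to the algebra generated
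by $z$ and the sections of $f$.

\medskip

The proof uses neither a multiplicity estimate nor a criterion of algebraic
independence. A relation at $\alpha$ becomes a relation $P=0$ between the values
of the sections at $\alpha^m$. In Section~\ref{sec:count}, two applications of
Siegel's lemma show that a bounded power of $P$ lies, locally, in the ideal of the
specialized approximate functional relations. These relations may define a
singular scheme. In Section~\ref{sec:defl} we replace it by a smooth variety,
adapting the deflation method of numerical algebraic geometry \cite{LVZ}. The
osculating space of this variety turns out to be nearly defined over $\kk(x)$,
so it is the same at all places (Section~\ref{sec:place}). This step rests on a
finite form of the rationality theorems of Fatou, P\'olya and Carlson
\cite{Fa,Ca}, proved in Section~\ref{sec:rat}, which plays the part of the
regularity lemma of \cite[\S4]{Ph}. The statements above are deduced in
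Section~\ref{sec:appl}.

\section{Heights and orders}\label{sec:heights}

In Sections~\ref{sec:heights} to~\ref{sec:place} we fix a number field $\kk$ of
degree $\kappa$ with ring of integers $\OO$, an element $\alpha\in\kk^\times$, two
places $v,w$ at which $|\alpha|<1$, and an integer $D\ge1$. Absolute values extend
the usual ones on $\mathbf Q$. The constants $c,c_0,c_1,\dots$ depend only on
these data, and the integer $m$ is sufficiently large in terms of them. We put
\[
\omega=\alpha^m,\qquad \lambda=\log m,\qquad Z=\exp(\lambda^{11}).
\]

For $u\in\{v,w\}$ let $\nu_u(y)=\log|y|_u/\log|\omega|_u$. Thus $y$ is close to
$0$ when $\nu_u(y)$ is large. The function $\nu_u$ is additive on products. On a
sum of $s$ terms it is at least the minimum of its values on the terms, minus
$\log s$. By Liouville's inequality, if $y\in\kk^\times$ then $|\nu_u(y)|$ is at
most $\kappa$ times the logarithmic Weil height of $y$.

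Write $\|y\|$ for the largest modulus of a conjugate of $y$. For a polynomial $A$
over $\OO$ let $h(A)=\log\max(1,\sum\|y\|)$, where $y$ runs over the coefficients
of $A$. Then $h(AB)\le h(A)+h(B)$. The symbol $\ord$ denotes the order at $x=0$.

\begin{lem}\label{lem:dom}
There is $c_0>0$ such that every nonzero $A\in\OO[x]$ with $h(A)\le c_0m$
satisfies $|\nu_u(A(\omega))-\ord A|\le1$ for $u\in\{v,w\}$.
\end{lem}

\begin{proof}
The first nonzero coefficient of $A$ has absolute value between
$e^{-\kappa c_0m}$ and $e^{c_0m}$. After division by $\omega^{\ord A}$, the other
terms contribute at most $e^{c_0m}|\omega|_u$. It suffices to take $c_0$ small.
\end{proof}

We use Siegel's lemma in the following forms, see \cite[\S2.9]{BG}. Consider $E$
homogeneous linear equations in $U>E$ unknowns, with coefficients $y$ satisfying
$\|y\|\le H$, where $H\ge1$. Over $\mathbf Z$ they have a nonzero solution bounded
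by $(UH)^{E/(U-E)}$. Over $\OO$ they have one bounded by $c(cUH)^{E/(U-E)}$.

Until the end of Section~\ref{sec:place} we consider the following objects:
\begin{itemize}
\item variables $X=(X_1,\dots,X_n)$, with $1\le n\le\lambda^2$;
\item a real number $h$ with $\lambda^{11}\le h\le\sqrt m$;
\item a vector $F\in\OO[x]^n$ with $h(F_i)\le h$, and the point
$\xi=F(\omega)\in\kk^n$;
\item a polynomial $P\in\OO[X]$ with $\deg P\le D$ and $h(P)\le m^2$.
\end{itemize}
The degrees of the $F_i$ are unrestricted. Our aim is to show that if $P(\xi)$ is
very close to $0$ at $v$, then it is close to $0$ at $w$. Precision is measured in
powers of $Z$. A \emph{window} is an interval $[a,b]\subset[1,\sqrt m]$ of such
exponents.

For $Q\in\kk[x,X]$ we put $Q[F]=Q(x,F(x))$ and $\ord Q=\ord Q[F]$. This order
extends to fractions whose denominator does not vanish at $F$. We say that
$Q\in\OO[x,X]$ has \emph{size} at most $\sigma$ if
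\[
\deg_XQ\le\sigma,\qquad \deg_xQ\le\sigma\exp(2\lambda^6),\qquad h(Q)\le\sigma h .
\]
We call $Q$ \emph{small} if it has size at most $\sqrt m/h$. In that case
$h(Q[F])\le2\sqrt m$, and Lemma~\ref{lem:dom} gives
\begin{equation}\label{eq:dom}
\ord Q-1\le\nu_u(Q(\omega,\xi))\le\ord Q+1\qquad(u\in\{v,w\}).
\end{equation}
Sizes add under multiplication. For small polynomials, a partial derivative with
respect to $X_i$, or a sum of at most $e^h$ terms, increases the size by at
most~$1$. The polynomial $P$ is in general not small, which is the source of the
difficulty.

\section{Counting and specialization}\label{sec:count}

\begin{prop}\label{prop:count}
There is an integer constant $j_0\ge1$ with the following property. Suppose that
$\lambda^5h\le\sqrt m$, and let $[a,b]$ be a window with $b-a\ge\lambda^4$ and
$\nu_v(P(\xi))\ge Z^b$. Then there are a window $[a',b']\subset[a,b]$ of length at
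least $(b-a)\lambda^{-4}$ and an identity
\begin{equation}\label{eq:nil}
g(X)P(X)^j=\sum_{Q\in\mathcal Q}\gamma_Q\,Q(\omega,X),\qquad 0\le j\le j_0,
\end{equation}
such that:
\begin{enumerate}
\item $\mathcal Q$ consists of at most $Z$ polynomials, each of size at most
$\lambda^5$ and order at least $Z^{b'}$;
\item $g\in\kk[X]$ has degree at most $\lambda^4$, and its coefficients and the
$\gamma_Q\in\kk$ all satisfy $\nu_v\ge-Z$;
\item $\nu_v(g(\xi))\le2Z^{a'}$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $I=\lceil\lambda^3\rceil$ and $Y=\lceil\exp(\lambda^3)\rceil$. For
$0\le i\le I$ put
\[
d_i=(I-i)j_0D,\qquad M_i=Y^i,\qquad b_i=b-i(b-a)/I,\qquad
R_i=\lceil Z^{b_i}\rceil .
\]
Let $\mathcal P_d$ be the space of polynomials of $\kk[X]$ of degree at most $d$,
and let $n_1=\dim\mathcal P_{d_0}$. We have $d_0\le\lambda^4$,
$M_I\le\exp(2\lambda^6)$ and $\log n_1\le5\lambda^2\log\lambda$.

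Let $\varphi_iM_i$ be the rank of the map $Q\mapsto Q[F]\bmod x^{R_i}$ on the
polynomials with $\deg_XQ\le d_i$ and $\deg_xQ<M_i$. Since $R_i\ge M_i$, we have
$1\le\varphi_i\le n_1<2^I$. Hence there is $i<I$ with
$\varphi_i\le2\varphi_{i+1}$. We fix such an $i$ and put $d=d_i$, $M=M_{i+1}$ and
$[a',b']=[b_{i+1},b_i]$.

Let $\mathcal I\subset\mathcal P_d$ be spanned by the $Q(\omega,X)$, where $Q$ has
size at most $\lambda^5$, $\deg_XQ\le d$, $\deg_xQ<M_i$ and $\ord Q\ge R_i$. We
claim that
\begin{equation}\label{eq:codim}
\dim\mathcal P_d/\mathcal I\le2\varphi_i .
\end{equation}
Otherwise, take more than $2\varphi_i$ monomials that are independent modulo
$\mathcal I$. We look for a combination $Q$ of them, with coefficients in $\OO[x]$
of degree less than $M_i$, such that $\ord Q\ge R_i$. This is a system of at most
$\varphi_iM_i$ independent equations in more than twice as many unknowns. Its
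coefficients are bounded by $e^{dh}$. Siegel's lemma gives a nonzero solution of
size at most $\lambda^5$. By Lemma~\ref{lem:dom}, its nonzero coefficients in
$\OO[x]$ do not vanish at $\omega$. This contradicts the independence of the
monomials and proves~\eqref{eq:codim}.

The spaces $\mathcal I_j=\mathcal I+P^j\mathcal P_{d-jD}$, $0\le j\le j_0$, form a
decreasing chain between $\mathcal P_d$ and $\mathcal I$. So there is $j<j_0$ with
$\dim\mathcal I_j/\mathcal I_{j+1}\le2\varphi_i/j_0$. The subspace
\[
\mathcal N=\{g_0\in\mathcal P_{d_{i+1}}:\ g_0P^j\in\mathcal I_{j+1}\}
\]
then has codimension at most $4\varphi_{i+1}/j_0$. After clearing denominators,
$\mathcal I_{j+1}$ is spanned by polynomials $A$ over $\OO$ with
$h(A)\le m^3M_i$. By Cramer's rule, $\mathcal N$ is defined by at most
$4\varphi_{i+1}/j_0$ equations whose coefficients $y\in\OO$ satisfy
$\log\|y\|\le n_1^2m^4M_i\le M$.

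Now choose $\varphi_{i+1}M$ monomials in $(x,X)$, of degree less than $M$ in $x$
and at most $d_{i+1}$ in $X$, whose values at $F$ are independent modulo
$x^{R_{i+1}}$. We look for a combination $\Gamma$ of them with coefficients in
$\mathbf Z$ such that $\Gamma(\omega,X)\in\mathcal N$. Clear the denominators of
the powers of $\omega$ and expand in a basis of $\OO$. We get at most
$4\kappa\varphi_{i+1}/j_0$ equations over $\mathbf Z$, with coefficients bounded
by $e^{cmM}$, where $c$ does not depend on $j_0$. Siegel's lemma gives
$\Gamma\ne0$ with coefficients bounded by
\[
\exp\Big(\frac{8\kappa}{j_0M}\cdot2cmM\Big).
\]
We choose $j_0$ so that this is at most $e^{c_0m/2}$. Then $h(\Gamma[F])\le c_0m$
and $\ord\Gamma<R_{i+1}$. Lemma~\ref{lem:dom} gives
$\nu_v(\Gamma(\omega,\xi))\le Z^{a'}+1$.

By the definition of $\mathcal N$ we can write
\[
\Gamma(\omega,X)P^j=g_1P^{j+1}+\sum\gamma_QQ(\omega,X),
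\]
using at most $n_1$ of the generators of $\mathcal I_{j+1}$. By Cramer's rule, the
$\gamma_Q$ and the coefficients of $g_1$ can be taken of logarithmic height at
most $\exp(\lambda^7)$. Put $g=\Gamma(\omega,X)-g_1P$. Then~\eqref{eq:nil}, (1)
and (2) hold. Since $\nu_v(g_1(\xi)P(\xi))\ge Z^b-Z$ and $b\ge a'+1$, so does~(3).
\end{proof}

\section{Deflation}\label{sec:defl}

\begin{definition}
A \emph{chart} is a list $G=(G_1,\dots,G_\rho)$ of polynomials of $\OO[x,X]$,
together with a list of $\rho$ of the variables $X_i$, called \emph{bound}. The
other $t=n-\rho$ variables are \emph{free}, and $t$ is the \emph{dimension} of the
chart. Let $J$ be the Jacobian determinant of $G$ with respect to the bound
variables, with $J=1$ if $\rho=0$. The chart is \emph{adapted} to a window $[a,b]$
if $\ord J\le Z^a$ and $\ord G_l\ge Z^b$ for all $l$.
\end{definition}

Consider an adapted chart. For a free variable $X_i$, let $\delta_iA$ be the
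Jacobian determinant of $(G,A)$ with respect to the bound variables and $X_i$.
Then $\partial_i=\delta_i/J$ is the unique $\kk(x)$-derivation of $\kk(x,X)$ that
sends $X_i$ to $1$ and kills the $G_l$ and the other free variables. The
$\partial_i$ commute. For $\beta\in\mathbf N^t$ we put
$A^{(\beta)}=J^{2|\beta|}\partial^\beta A$. If $\epsilon_i$ denotes the unit
multi-index attached to $X_i$, then
\begin{equation}\label{eq:rec}
A^{(\beta+\epsilon_i)}=J\,\delta_iA^{(\beta)}-2|\beta|(\delta_iJ)A^{(\beta)} .
\end{equation}
It follows that if $A$ and the $G_l$ have size at most $\sigma\ge1$, then
$A^{(\beta)}$ is a polynomial of size at most $(1+|\beta|)\lambda^3\sigma$.

Let $N=\binom{n+D}{D}\le\lambda^{2D+1}$. \emph{From now on, the equations of a
chart are assumed to have size at most $\sigma$, where}
\begin{equation}\label{eq:standing}
\lambda^5\le\sigma\le\lambda^{-4D-8}\sqrt m/h .
\end{equation}
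This ensures that the derivatives $A^{(\beta)}$, $|\beta|\le j_0N$, of a
polynomial of size at most $\sigma$ are small. So are the minors of order at most
$N$ formed from them. Condition~\eqref{eq:standing} will be checked in
Section~\ref{sec:place}.

Fix the data given by Proposition~\ref{prop:count}. We say that a chart is
\emph{$\mu$-flat} for a window $[a,b]\subset[a',b']$ if it is adapted to $[a,b]$
and
\[
\ord\partial^\beta Q\ge Z^b\qquad(Q\in\mathcal Q,\ |\beta|\le\mu).
\]
The empty chart is $0$-flat for $[a',b']$.

\begin{lem}\label{lem:step}
Consider a chart that is $\mu$-flat for $[a,b]$, with $\mu<j_0N$. Let $\eta\ge2$
satisfy $(n+1)\eta\le b-a$. Then one of the following holds.
\begin{enumerate}
\item The same chart is $(\mu+1)$-flat for $[a,b-(n+1)\eta]$.
\item A chart of smaller dimension, with equations of size at most
$(1+\mu)\lambda^3\sigma$, is $(\mu+1)$-flat for a window of length $\eta-1$
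contained in $[a,b]$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathcal H$ be the set of the $Q^{(\gamma)}$ with $Q\in\mathcal Q$ and
$|\gamma|\le\mu$. Its members have order at least $Z^b$. Let $o_s$ be the least
order of a Jacobian determinant obtained by adjoining $s$ members of $\mathcal H$
to $G$ and binding $s$ more variables. We put $o_s=\infty$ if there is none. Let
$e_s=b-(n+1-s)\eta$. Since $o_0\le Z^{e_0}$, there is a largest $s\le n$ with
$o_s\le Z^{e_s}$.

Take a chart that realizes $o_s$, and denote its data by $J'$, $\delta_i'$,
$\partial_i'$. By the maximality of $s$,
\[
\ord\delta'_iH>Z^{e_{s+1}}\qquad(H\in\mathcal H).
\]
Each $\partial'_i$ kills $G$, so $\partial'_i=\sum_l(\partial'_iX_l)\partial_l$,
the sum being over the old free variables. By induction,
$\partial'^\beta=\sum_{|\gamma|\le|\beta|}b_{\beta\gamma}\partial^\gamma$ with
$J'^{2|\beta|}b_{\beta\gamma}\in\OO[x,X]$. Moreover
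\[
\partial'_i\partial^\gamma Q=\frac{\delta'_iQ^{(\gamma)}}{J^{2|\gamma|}J'}
-2|\gamma|\,\frac{\delta'_iJ}{JJ'}\,\partial^\gamma Q .
\]
Hence, for $|\beta|\le\mu$, both $\partial'^\beta Q$ and
$\partial'_i\partial'^\beta Q$ have order at least
\[
Z^{e_{s+1}}-(4\mu+4)Z^{e_s}\ge Z^{e_{s+1}-1}.
\]
If $s=0$ this gives (1). If $s\ge1$ it gives (2), with the window
$[e_s,e_{s+1}-1]$.
\end{proof}

Flatness of the functional relations passes to $P$ at the place $v$.

\begin{lem}\label{lem:flat}
Let $1\le p\le N$. If a chart is $j_0p$-flat for $[a,b]$ and $b-a\ge4$, then
$\nu_v(P^{(\beta)}(\omega,\xi))\ge Z^{b-2}$ for $|\beta|\le p$.
\end{lem}

\begin{proof}
Put $\mu=j_0p$. By~\eqref{eq:dom} we have $|\nu_v(J(\omega,\xi))|\le Z^a+1$. So we
may define a ring homomorphism
\[
\mathcal T:\kk[x,X]\to\kk[[y_1,\dots,y_t]],\qquad
\mathcal TA=\sum_\beta(\partial^\beta A)(\omega,\xi)\,y^\beta/\beta! .
\]
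It sends $x$ to $\omega$. Apply~\eqref{eq:dom} to the derivatives of the monomials
in $X$. This shows that the coefficients of degree at most $\mu$ of $\mathcal Tg$
and $\mathcal TP$ satisfy $\nu_v\ge-Z^{a+1}$. By~\eqref{eq:nil}, flatness
and~\eqref{eq:dom}, those of $\mathcal T(gP^j)$ satisfy $\nu_v\ge Z^b/2$.

Let $\hat g$ and $\hat P$ be the truncations of $\mathcal Tg$ and $\mathcal TP$ at
degree $\mu$. Put $\theta=Z^{b-1}$ and
\[
\nu^*\Big(\sum_\beta c_\beta y^\beta\Big)
=\min_\beta\big(\nu_v(c_\beta)+\theta|\beta|\big).
\]
The product $\hat g\hat P^j$ agrees with $\mathcal T(gP^j)$ up to degree $\mu$,
and its other coefficients satisfy $\nu_v\ge-Z^{a+2}$. Therefore
$\nu^*(\hat g\hat P^j)\ge(\mu+1)\theta-Z^{a+2}$.

At a finite place $\nu^*$ is additive, by Gauss's lemma. At an infinite place we
use Gelfond's lemma \cite[Lemma 1.6.11]{BG}: the maximum modulus of the
coefficients is multiplicative up to a factor $2^{\pm e}$, where $e$ is the sum of
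the partial degrees of the product. In both cases
\[
\nu^*(\hat g)+j\,\nu^*(\hat P)\ge(\mu+1)\theta-2Z^{a+2},
\]
the second term on the left being absent if $j=0$. Now
$\nu^*(\hat g)\le\nu_v(g(\xi))\le2Z^a$. This forces $j\ge1$ and
\[
\nu^*(\hat P)\ge(\mu+\tfrac12)\theta/j_0=p\theta+\theta/(2j_0).
\]
So the coefficients of $\hat P$ of degree at most $p$ satisfy
$\nu_v\ge\theta/(2j_0)$, and the lemma follows.
\end{proof}

\section{Rationality}\label{sec:rat}

Fatou proved that an algebraic power series with integer coefficients that
converges in the unit disc is rational. We need a version for quotients, at finite
precision. As in the P\'olya--Carlson theorem, the gain comes from continuation
across an arc of the unit circle. We exploit it through an auxiliary function and
Jensen's inequality, in the manner of \cite[Chapter VIII]{An}.

\begin{lem}\label{lem:fatou}
Let $S\ge1$ with $\log S\le m^{2/3}$, and let $R\ge SZ^{25}$. Let $A,B\in\OO[x]$
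satisfy $h(A),h(B)\le2\sqrt m$ and $\ord B\le S$. Suppose that
$\ord\Phi(x,A/B)\ge R$ for some nonzero $\Phi\in\OO[x,y]$ with $\deg\Phi\le Z$ and
$h(\Phi)\le Z$. Then there are $p,q\in\OO[x]$ with $q\ne0$ and
\[
\deg p,\deg q\le SZ^{18},\qquad h(p),h(q)\le m^{3/4},\qquad
\ord(qA-pB)\ge RZ^{-7}.
\]
\end{lem}

\begin{proof}
Let $M=2\lceil SZ^{17}\rceil$. Siegel's lemma gives $p,q$, not both zero, of
degree less than $M$, with $h(p),h(q)\le m^{3/4}$ and
\[
T:=\ord(qA-pB)\ge3M/2 .
\]
Since $\ord B\le S$, we have $q\ne0$. Assume that $T<RZ^{-7}$. We embed $\kk$ in
$\mathbf C$ and put
\[
\delta=Z^{-3},\qquad \rho=1-\delta^3,\qquad \rho_1=1-\delta^3/2,\qquad K=Z^{10}.
\]

\emph{Removing the denominator.} The first nonzero coefficient of $B$ has modulus
at least $e^{-2\kappa\sqrt m}$. By Jensen's formula, $B$ has at most
$2m\delta^{-3}$ zeros $\beta$ with $0<|\beta|<\rho_1$. Put
$B_0=x^{\ord B}\prod(x-\beta)$, the product being over these zeros, and $U=B_0/B$.

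Let $\Omega$ be the quotient of $B/x^{\ord B}$ by its Blaschke product in the disc
of radius $\rho_1$. The function $2\sqrt m-\log|\Omega|$ is harmonic and
nonnegative in that disc, and at most $m$ at $0$. By Harnack's inequality it is at
most $4m\delta^{-3}$ for $|x|\le\rho$. Since
$U=\Omega^{-1}\prod\big((\rho_1^2-\bar\beta x)/\rho_1\big)$, the function $U$ is
holomorphic for $|x|\le\rho$, with $|U|\le e^K$ there and $|U(0)|\ge e^{-K}$.

The function $E=U(qA-pB)$ thus has order $T$, and its first nonzero coefficient
has modulus at least $e^{-2K}$. Schwarz's lemma gives
\begin{equation}\label{eq:schwarz}
|E(x)|\le e^{2K}(|x|/\rho)^T\qquad(|x|\le\rho).
\end{equation}

\emph{Choosing a branch.} Let $d$ be the degree of $\Phi$ in $y$, which is
positive because $R>Z$, and let $\phi(x)$ be its leading coefficient. Together,
$\phi$ and the discriminant of the squarefree part of $\Phi$ have at most $3Z^2$
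zeros. Choose $\zeta$ of modulus $1$ at distance at least $4\delta$ from all of
them. In the disc $|x-\zeta|<3\delta$ we have $\Phi=\phi\prod_{i=1}^d(y-y_i)$ with
holomorphic $y_i$. In this disc $|\phi|\ge e^{-\kappa Z}\delta^Z\ge e^{-Z^2}$, and
so $|y_i|\le e^{2Z^2}$.

On the domain $\mathcal D=\{|x-\zeta|<3\delta,\ |x|<\rho\}$, the functions
$\psi_i=UA-B_0y_i$ are bounded by $e^{2K}$. They satisfy
$\phi\prod\psi_i=B_0^d\,\Phi(x,A/B)$. The right-hand side is holomorphic and
bounded by $e^{3KZ}$ for $|x|\le\rho$, and has order at least $R$. Hence
$\prod|\psi_i|\le e^{-\delta R/4}$ on the circle of centre $(1-\delta)\zeta$ and
radius $\delta/2$.

One of the $\psi_i$ is therefore at most $e^{-\delta R/(4Z)}$ on a proportion at
least $1/Z$ of this circle. We fix this $i$. Poisson's inequality gives
$\log|\psi_i|\le2K-\delta R/(12Z^2)$ on the concentric disc of radius $\delta/4$.
Put $\varepsilon=10^{-3}$ and
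\[
\mathcal K=\{|x-\zeta|\le2\delta,\ |x|\le1-\varepsilon\delta\}.
\]
Seen from any point of $\mathcal K$, the harmonic measure of that disc in
$\mathcal D$ is at least an absolute constant, as one sees by rescaling by
$\delta$. The two-constants theorem gives $\log|\psi_i|\le-RZ^{-6}$ on
$\mathcal K$.

The function $\tilde E=B_0(qy_i-p)$ is holomorphic for $|x-\zeta|<3\delta$, and
$E-\tilde E=q\psi_i$. Since $T<RZ^{-7}$, we obtain
\begin{equation}\label{eq:close}
|E-\tilde E|\le e^{-2T}\quad\text{on }\mathcal K .
\end{equation}

\emph{The gain.} We have $|\tilde E|\le e^{3K}\max(1,|x|)^{M+S}$ and
$M+S\le3T/4$. Consider the subharmonic function
\[
\chi(x)=\log|\tilde E(x)|-3K-T\log(|x|/\rho)
\]
on the circle $|x-\zeta|=2\delta$. It satisfies:
\begin{itemize}
\item $\chi\le0$ where $|x|\le1-\varepsilon\delta$, by~\eqref{eq:schwarz}
and~\eqref{eq:close};
\item $\chi\le2\varepsilon\delta T$ where $1-\varepsilon\delta\le|x|\le1$;
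\item $\chi\le-\frac T4\log|x|$ where $|x|\ge1$.
\end{itemize}
On a third of the circle we have $|x|\ge1+\delta$, hence $\chi\le-\delta T/8$. At
the points with $|x-\zeta|\le\delta$ the Poisson kernel is at least $1/3$, so
\[
\chi(x)\le2\varepsilon\delta T-\delta T/72\le-\delta T/100 .
\]

A proportion at least $\delta/7$ of the circle $|x|=1-\delta/2$ lies in the disc
$|x-\zeta|\le\delta$, and hence in $\mathcal K$. There~\eqref{eq:close} gives
$\log|E(x)(x/\rho)^{-T}|\le3K+1-\delta T/100$. On the rest of that circle we
use~\eqref{eq:schwarz}. Jensen's inequality now yields
\[
-2K-2\delta^3T\le3K+1-\delta^2T/700 .
\]
Thus $T\le10^4Z^{16}$, which contradicts $T\ge M\ge Z^{17}$.
\end{proof}

We apply this to a function that has an approximate critical point at $F$.

\begin{prop}\label{prop:crit}
Consider a chart adapted to $[a,b]$, with $b-a\ge26$. Let $A,B\in\OO[x,X]$ be
small, with $\ord B\le Z^a$. Suppose that $C_i=B\delta_iA-A\delta_iB$ has order at
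least $Z^b$ for every free variable $X_i$. Then there are $p,q\in\OO[x]$ with
$q\neq0$ and
\[
\deg p,\deg q\le Z^{a+18},\qquad h(p),h(q)\le m^{3/4},\qquad
\ord(qA-pB)\ge Z^{b-8}.
\]
\end{prop}

\begin{proof}
The $n+1$ polynomials $G_l$, $C_i$ and $By-A$ have total degree at most
$Y_1=\lfloor\exp(\lambda^7)\rfloor$. Put $Y_2=Y_1^{n+1}\le\exp(2\lambda^9)$. Let
$V$ be the set of their common zeros $(x,X,y)$ over $\Qb$ at which $JB\ne0$.

For fixed $x$, the points of $V$ are critical points of $A/B$ on the smooth
variety $\{G=0,\ JB\ne0\}$, and $y$ is the critical value. In characteristic zero
there are finitely many critical values. So the projection of $V$ to the
$(x,y)$-plane has dimension at most~$1$. By B\'ezout's inequality, it lies in the
zero set of a nonzero polynomial $\Phi(x,y)$ of degree at most $Y_2$. As $V$ is
defined over $\kk$, we may take $\Phi$ over $\kk$.

Put $\Theta=B^{Y_2}\Phi(x,A/B)$. The polynomial $JB\Theta$ vanishes at all common
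zeros of the $G_l$ and $C_i$. By Koll\'ar's effective Nullstellensatz \cite{Ko}, a
power of it with exponent at most $Y_1^{n+1}=Y_2$ lies in the ideal that they
generate. Substituting $F$ for $X$, we find
\[
\ord\Theta\ge Z^b/Y_2-2Z^a .
\]
This inequality is a linear system in the at most $(Y_2+1)^2$ coefficients of
$\Phi$. Its coefficients lie in $\OO$ and are bounded by $\exp(2\sqrt m\,Y_2)$. By
Cramer's rule we may replace $\Phi$ by a nonzero solution over $\OO$ with
$h(\Phi)\le Z$. Then $\ord\Phi(x,A/B)\ge Z^{b-1}$. It remains to apply
Lemma~\ref{lem:fatou} to $A[F]$ and $B[F]$, with $S=Z^a$ and $R=Z^{b-1}$.
\end{proof}

\section{Change of place}\label{sec:place}

\begin{lem}\label{lem:osc}
Consider a chart adapted to $[a,b]$, with $b-a\ge50(N+1)$. If
$\nu_v(P^{(\beta)}(\omega,\xi))\ge Z^b$ for all $|\beta|\le N$, then
$\nu_w(P(\xi))\ge Z^a$.
\end{lem}

\begin{proof}
Let $\Psi$ be the row of the $N$ monomials in $X$ of degree at most $D$. Write
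$P=\Psi\mathbf u$ with $\mathbf u\in\OO^N$. For $s\ge1$, consider the $s\times s$
minors of the matrix with rows $\Psi^{(\beta)}$, $|\beta|\le s-1$, that involve
the row $\beta=0$. Let $o_s$ be the least order of such a minor, with
$o_s=\infty$ if there is none. Then $o_1=0$ and $o_{N+1}=\infty$. Put
$\eta=(b-a)/(N+1)$, take the largest $s$ with $o_s\le Z^{a+s\eta}$, and let
\[
[a_1,b_1]=[a+s\eta,\ a+(s+1)\eta-1].
\]

Let $\Delta$ be a minor that realizes $o_s$, and let $\mathcal M$ be the
$s\times N$ matrix formed by the corresponding rows. A subscript $0$ will denote
restriction to the columns of $\Delta$. Put
$\mathcal E=\mathcal M_0^{-1}\mathcal M$. Its entries have the form $A/\Delta$,
where $A$ is zero or, up to sign, a minor of $\mathcal M$.

For a row $y$, the entries of $y-y_0\mathcal E$ are the minors obtained by
bordering $\Delta$ with $y$, divided by $\pm\Delta$. They vanish if $y$ is a row
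of $\mathcal M$. Now
\[
\partial_i\mathcal E=\mathcal M_0^{-1}
\big(\partial_i\mathcal M-(\partial_i\mathcal M)_0\,\mathcal E\big),
\]
and by~\eqref{eq:rec} the row $\partial_i\Psi^{(\beta)}$ is
$J^{-2}\Psi^{(\beta+\epsilon_i)}$ plus a multiple of $\Psi^{(\beta)}$. So the
entries of $J^2\Delta^2\partial_i\mathcal E$ have order at least $o_{s+1}$.
Therefore $\Delta\delta_iA-A\delta_i\Delta$ has order at least $Z^{b_1}$.

Apply Proposition~\ref{prop:crit}, with the window $[a_1,b_1]$, to each entry of
$\mathcal E$. By Lemma~\ref{lem:dom}, each of the resulting polynomials $q$
satisfies $|\nu_u(q(\omega))|\le Z^{a_1+18}+1$. Let $\mathcal E^*$ be the matrix
of the numbers $p(\omega)/q(\omega)\in\kk$. The same lemma, applied to
$(qA-p\Delta)[F]$, gives entry by entry
\begin{equation}\label{eq:both}
\nu_u\big(\mathcal E(\omega,\xi)-\mathcal E^*\big)\ge Z^{b_1-9}
\qquad\text{for both }u=v\text{ and }u=w .
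\end{equation}

The entries of $\mathcal M\mathbf u$ are among the $P^{(\beta)}$. By the
hypothesis and~\eqref{eq:dom}, those of $\mathcal E(\omega,\xi)\mathbf u$ satisfy
$\nu_v\ge Z^{b-1}$. By~\eqref{eq:both}, those of $\mathcal E^*\mathbf u$ satisfy
$\nu_v\ge Z^{b_1-10}$. But the latter are elements of $\kk$ of logarithmic height
at most $Z^{a_1+19}$, and $b_1-a_1\ge49$. Liouville's inequality gives
$\mathcal E^*\mathbf u=0$.

We now use~\eqref{eq:both} at $w$. The entries of
$\mathcal E(\omega,\xi)\mathbf u$ satisfy $\nu_w\ge Z^{b_1-10}$. Since $\Psi$ is a
row of $\mathcal M$, we have $P=\Psi_0\mathcal E\mathbf u$. Hence
$\nu_w(P(\xi))\ge Z^{b_1-11}\ge Z^a$.
\end{proof}

\begin{prop}\label{prop:transfer}
There is a constant $c_2$ with the following property. Let $s\ge1$ be an integer
and $\Lambda=\lambda^{c_2s}$. Suppose that $h\Lambda\le\sqrt m$, and that either
\[
n\le s,\qquad\text{or}\qquad \deg P\le1\ \text{ and }\ n\le s(s+1)/2 .
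\]
If $[a,b]$ is a window with $b-a\ge\Lambda$ and $\nu_v(P(\xi))\ge Z^b$, then
$\nu_w(P(\xi))\ge Z^a$.
\end{prop}

\begin{proof}
We argue by induction on $s$. Apply Proposition~\ref{prop:count}. Starting from
the empty chart, apply Lemma~\ref{lem:step} for $\mu=0,1,\dots$, at most $j_0N$
times. Each time, take $\eta$ equal to the length of the current window divided by
$2(n+1)j_0N$.

The steps of type (1), taken together, divide the length of the window by at
most~$2$. A step of type (2) divides the length, and multiplies the size of the
equations, by at most a fixed power of $\lambda$. So there is $c_1$ such that,
after $\iota$ steps of type (2), the equations have size at most
$\lambda^{c_1(\iota+1)}$ and the window has length at least
$\Lambda\lambda^{-c_1(\iota+1)}$. We shall always have $\iota\le j_0+s$. If $c_2$
is large enough, condition~\eqref{eq:standing} and all the conditions on lengths
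of windows are therefore satisfied. Let $t$ be the dimension of the $j_0$-flat
chart reached after $j_0$ steps.

\emph{Suppose that $t\le s$.} This is always the case if $n\le s$, and in
particular if $s=1$. We continue until the chart is $j_0N$-flat. At most $t$
further steps have type (2), since each of them lowers the dimension. Let
$[a_1,b_1]$ be the last window. We conclude by Lemma~\ref{lem:flat} with $p=N$,
followed by Lemma~\ref{lem:osc} for the window $[a_1,b_1-2]$.

\emph{Suppose that $t>s$.} Then $s\ge2$ and $P=u_0+\sum_lu_lX_l$. We stop at the
$j_0$-flat chart, whose window we call $[a_1,b_1]$. For each free variable $X_i$
put
\[
P_i=P^{(\epsilon_i)}=u_iJ^2+\sum_{l\ \mathrm{bound}}u_lX_l^{(\epsilon_i)} .
\]
Put also
\[
P_0=J^2P-\sum_{i\ \mathrm{free}}X_iP_i
=u_0J^2+\sum_{l\ \mathrm{bound}}u_l
\Big(J^2X_l-\sum_{i\ \mathrm{free}}X_iX_l^{(\epsilon_i)}\Big).
\]
By Lemma~\ref{lem:flat} with $p=1$, the values at $(\omega,\xi)$ of $P_0$ and of
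the $P_i$ satisfy $\nu_v\ge Z^{b_1-3}$.

Each of $P_0$ and the $P_i$ is a linear form, with coefficients among the $u_l$,
in
\[
n-t+1\le n-s\le s(s-1)/2
\]
polynomials. Since $\iota\le j_0$, these polynomials have size at most
$\lambda^c$, and $b_1-a_1-4\ge\Lambda\lambda^{-c}$, where $c$ does not depend on
$s$ or $c_2$. Substitute $F$ for $X$ in them. If $c_2\ge c+1$, the induction
hypothesis applies to each linear form, with $s-1$ in place of $s$, with
$2\lambda^ch$ in place of $h$, and with the window $[a_1+1,b_1-3]$. So the values
of $P_0$ and of the $P_i$ satisfy $\nu_w\ge Z^{a_1+1}$. Finally
$J^2P=P_0+\sum X_iP_i$ and $\nu_w(J(\omega,\xi))\le Z^{a_1}+1$. Hence
$\nu_w(P(\xi))\ge Z^{a_1}\ge Z^a$.
\end{proof}

\begin{rem}
Sections~\ref{sec:count} and~\ref{sec:rat} lose only factors that are polynomial
in the number of variables. The restriction~\eqref{eq:hyp} comes from the
iteration above, in which heights are multiplied by such a factor about $\sqrt n$
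times in succession. We do not know how to avoid this when the functional
relations define a very singular scheme.
\end{rem}

\section{Descent and transcendence}\label{sec:appl}

\begin{cor}\label{cor:global}
Let $\ff=(f_1,\dots,f_\ell)$ be a family of tempered series of $\kk[[z]]$, and let
$\Pi\in\kk[Y_1,\dots,Y_\ell]$. Suppose either that $\deg\Pi\le1$
and~\eqref{eq:hyp} holds, or that $\ff$ satisfies the hypothesis of
Theorem~\ref{thm:alg}. Let $\alpha\in\kk^\times$, and let $v,w$ be places at which
$|\alpha|<1$. If $\Pi(\ff(\alpha)_v)=0$, then $\Pi(\ff(\alpha)_w)=0$.
\end{cor}

\begin{proof}
We may assume that $\ff\ne0$ and that $\Pi$ has coefficients in $\OO$. Put
$D=\max(1,\deg\Pi)$ and
\[
s=\Big\lfloor\frac{\lambda}{5c_2\log\lambda}\Big\rfloor,\qquad
\Lambda=\lambda^{c_2s}\le m^{1/5},\qquad R=\lceil Z^{\Lambda+2}\rceil,\qquad
h=m^{1/4}.
\]
There are arbitrarily large $m$ with $r_{\ff}(m)\le s(s+1)/2$ in the first case,
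and with $r_{\ff}(m)\le s$ in the second. Take such an $m$, large also in terms of
$\ff$ and~$\Pi$.

Let $\ff^*$ be the truncation of $\ff$ below degree $mR$. Since $\ff$ is tempered,
$\nu_u(f_i(\alpha)_u-f_i^*(\alpha))\ge R/2$ for $u\in\{v,w\}$. Moreover
$\log(mR)=o(h)$. So there is a positive integer $q\le e^h$ such that every section
$A$ of one of the $qf_i^*$ lies in $\OO[x]$ and satisfies $h(A)\le h$. Choose among
these sections a basis $F_1,\dots,F_n$ of their span. Then $n\le r_{\ff}(m)$.

If $A_0,\dots,A_{m-1}$ are the sections of $qf_i^*$, then
$qf_i^*(\alpha)=\sum_j\alpha^jA_j(\omega)$. Express the $A_j$ in the basis by
Cramer's rule and clear denominators. We obtain a nonzero $\tau\in\OO$ and linear
forms $L_i\in\OO[X]$ with
\[
\tau f_i^*(\alpha)=L_i(\xi),\qquad \log\|\tau\|=O(m),\qquad h(L_i)=O(m).
\]
The polynomial $P=\tau^D\Pi(L_1/\tau,\dots,L_\ell/\tau)$ satisfies $h(P)\le m^2$
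and $\nu_v(P(\xi))\ge R/3\ge Z^{\Lambda+1}$. Proposition~\ref{prop:transfer}, with
the window $[1,\Lambda+1]$, gives $\nu_w(P(\xi))\ge Z$. Hence
$|\Pi(\ff(\alpha)_w)|_w\le|\alpha|_w^{mZ/2}$. We let $m$ tend to infinity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The first assertion is a case of Corollary~\ref{cor:global}. If $f=\sum a_nz^n$,
the coefficient of $z^n$ in $g=f/(z-\alpha)$ is $-\sum_{j\le n}a_j\alpha^{j-n-1}$.
At a place with $|\alpha|_w\ge1$ its absolute value is at most
$\max_{j\le n}|a_j|_w$, multiplied by $n+1$ if $w$ is infinite. At each of the
finitely many other places it equals $\sum_{j>n}a_j\alpha^{j-n-1}$, which is
bounded by a fixed power of $n+2$. So $g$ is tempered.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:desc} and~\ref{thm:alg}]
The hypotheses are preserved when $\kk$ is enlarged. Let $\Pi$ be a relation at
the place $v$, homogeneous and linear in the case of Theorem~\ref{thm:desc}. Its
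coefficients lie in a finite Galois extension $\kk'$ of $\kk$. By
Corollary~\ref{cor:global}, it is a relation at every place of $\kk'$ at which
$|\alpha|<1$.

For $\gamma\in\operatorname{Gal}(\kk'/\kk)$, apply this to the place
$y\mapsto|\gamma y|_v$. It shows that the conjugate polynomial $\Pi^\gamma$ is
again a relation at $v$. The space of relations over $\kk'$ is thus stable under
the Galois group, so it is spanned by relations over $\kk$. The last assertion of
Theorem~\ref{thm:desc} follows by considering the family $(1,f_i)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tr}]
Let $f=\sum a_nz^n$ and $\kk=\mathbf Q(\alpha)$. If $y=f(\alpha)$ is algebraic,
then $y\in\kk$ by Theorem~\ref{thm:desc}. Put
\[
t_n=\alpha^{-n}\Big(y-\sum_{j<n}a_j\alpha^j\Big).
\]
Theorem~\ref{thm:main}, applied to $f-y$, gives $t_n=\sum_{j\ge0}a_{n+j}\alpha^j$
at every place where $|\alpha|<1$. Since $\alpha$ has no conjugate of modulus $1$,
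these two expressions show that $t_n$ is bounded at every infinite place. They
also give $|t_n|_w\le\max(1,|y|_w)$ at every finite place. So the $t_n$ take
finitely many values.

As $\alpha$ is not a unit, $|\alpha|_w\ne1$ at some finite place $w$. If
$|\alpha|_w<1$, the number $t_n$ determines the sequence $(a_{n+j})_{j\ge0}$, so
$(a_n)$ is eventually periodic. Suppose that $|\alpha|_w>1$. There is $p\ge1$ such
that $t_n=t_{n+p}$ for infinitely many $n$. For these $n$,
\[
\Big|\sum_{j=1}^n(a_{n-j}-a_{n+p-j})\alpha^{-j}\Big|_w
\le\max(1,|y|_w)\,|\alpha|_w^{-n}.
\]
Hence $a_i=a_{i+p}$ for $i_0\le i<n$, with $i_0$ independent of $n$. Again $(a_n)$
is eventually periodic, contrary to the hypothesis.
\end{proof}

\begin{exes}\label{exes}
1) Let $\ff$ be as in Theorem~\ref{thm:Ph}. Its coefficients of index $n\ge1$ are
linear combinations of boundedly many coefficients of index at most $n/q$, with
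multipliers in a fixed finite set. So $\ff$ is tempered. By iterating the
equation, one sees that its sections modulo $q^i$ lie in the span of the
$x^jf_l(x)$ with $j\le\deg A$. Thus Theorems~\ref{thm:desc} and~\ref{thm:alg}
apply, and we recover Theorem~\ref{thm:Ph} without Nishioka's theorem.

2) Consider a chain $\ff_i(z)=A_i(z)\ff_{i+1}(z^{q_i})$, $i\ge0$. Here the
integers $q_i\ge2$ are arbitrary, $\ff_i$ has $N_i$ components, and $A_i$ is any
matrix of polynomials of degree less than $q_i$. Then
$r_{\ff_0}(q_0\cdots q_{i-1})\le N_i$. Theorem~\ref{thm:desc} applies as soon as
$\ff_0$ is tempered and $N_i=o((i/\log i)^2)$ along a subsequence. The $A_i$ need
be neither square nor of maximal rank.

3) Let $s(n)$ be the sum of the binary digits of $n$. Let
$\phi:\mathbf N\to\{0,1\}$ be any function and $f=\sum\phi(s(n))z^n$. For $j<2^i$
we have $s(2^in+j)=s(n)+s(j)$, so $r_f(2^i)\le i+1$ and~\eqref{eq:hyp} holds. For
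every $p\ge1$ there are arbitrarily large $i<j$ with
$2^i+2^j\equiv2^{j+1}\pmod p$. Hence the coefficients are not eventually periodic
if $\phi(1)\ne\phi(2)$. Taking for $\phi$ the indicator function of the primes
gives the example of the introduction.
\end{exes}

\end{document}
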